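\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,esint,cite}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\CP{\mathbb{CP}}
\def\FS{\omega_{FS}}
\numberwithin{equation}{section}

\title[Picard theorems for finite distortion curves]{Finite distortion curves: Picard theorems and the second main theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Picard theorems for quasiregular curves and for curves of finite distortion. An entire $\omega$-curve in $\CP^m$ which omits the hyperplanes $z_i=0$ and $z_i=z_j$ is constant. This holds in every dimension, for every volume form $\omega$, and under a sharp growth condition on the distortion. In contrast, arbitrarily many hyperplanes in general position can be omitted. For constant coefficient $n$-forms in $\R^m$ we prove a Picard theorem with finitely many affine subspaces of codimension $n$. We also extend Ahlfors' second main theorem to arbitrary maps of surfaces into $\CP^m$. This gives a short proof of Yamanoi's theorem on moving targets, with explicit constants and with no loss of $\varepsilon$.
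\end{abstract}

\maketitle

\section{Introduction}

Picard's theorem does not depend on conformality. Ahlfors \cite{Ahlfors} derived it from an inequality between length and area for covering surfaces, and so extended it, together with the second main theorem of Nevanlinna, to planar mappings of bounded or slowly growing distortion. In higher dimensions Rickman \cite{Rickman80} showed that a non-constant $K$-quasiregular mapping of $\R^n$ omits at most $q(n,K)$ points. For $n\geq 3$ the dependence on $K$ cannot be removed \cite{Rickman85,DP}. A version for mappings of finite distortion is due to Rajala \cite{Rajala}.

Pankka \cite{Pankka} introduced \emph{quasiregular curves} as a common generalization of quasiregular mappings and holomorphic curves, and Hitruhin and Tsantaris \cite{HT} allowed their distortion to be unbounded. Let $N$ be a Riemannian manifold and $2\leq n\leq \dim N$. An \emph{$n$-volume form} on $N$ is a smooth closed $n$-form $\omega$ without zeros. We write $\|\omega\|$ for its pointwise comass and $|Df|$ for the operator norm of a differential.

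\begin{definition}[Finite distortion $\omega$-curve]\label{def}
Let $\Omega\subset\R^n$ be open. A continuous map $f\in W^{1,n}_{loc}(\Omega,N)$ is a finite distortion $\omega$-curve if
\begin{equation}\label{eqdist}
(\|\omega\|\circ f)\,|Df|^n\leq K_f\,(\star f^*\omega)\quad\text{a.e. in }\Omega
\end{equation}
for some measurable $K_f\colon\Omega\to[1,\infty)$. It is a $K$-quasiregular $\omega$-curve if $K_f\leq K$.
\end{definition}

We have put continuity and $W^{1,n}$-regularity into the definition. When they follow from \eqref{eqdist} is the subject of \cite{HT}, where it is shown that continuity can fail even for exponentially integrable distortion.

Much of the analytic theory of mappings is now available for curves. There are results on higher integrability \cite{OP,HT}, removability \cite{Ikonen}, equidistribution and cohomology \cite{Heikkila1,Heikkila2}, and rescaling \cite{IP}, as well as a Liouville theorem \cite{Pankka}. To our knowledge no Picard theorem was known. The usual proofs rely on a differential equation for $\log|f-a|$ or on the covering properties of $f$. A quasiregular curve has neither, and it can even be constant on a half-plane without being constant \cite{IVV}.

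We start with the target $\CP^m$. We equip it with the Fubini--Study metric, scaled so that its K\"ahler form $\FS$ gives a line area one. A holomorphic curve $\C\to\CP^m$ which omits $2m+1$ hyperplanes in general position is constant, see \cite{Green}, and Duval \cite{Duval} proved an almost complex version for $m=2$. Our first result shows that nothing of this kind is true for quasiregular curves.

\begin{theorem}\label{thmgeneral}
For all $m\geq2$, $q\geq1$ and $K>1$ there are $q$ hyperplanes in general position in $\CP^m$ and a non-constant $K$-quasiregular $\FS$-curve $f\colon\C\to\CP^m$ which omits all of them.
\end{theorem}

Picard's theorem does hold for hyperplanes in \emph{special} position. Let
\[
\Delta=\Big\{[z_0:\dots:z_m]\in\CP^m\colon \prod_i z_i\prod_{i<j}(z_i-z_j)=0\Big\}.
\]
For $m=1$ this is the set $\{0,1,\infty\}$, and for $m=2$ it consists of the six lines through pairs of four points. We write $B_r$ and $S_r$ for the ball and the sphere of radius $r$ about the origin.

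\begin{theorem}\label{thmpicard}
Let $2\leq n\leq 2m$ and let $\omega$ be any $n$-volume form on $\CP^m$.
\begin{enumerate}
\item A finite distortion $\omega$-curve $f\colon\R^n\to\CP^m\setminus\Delta$ is constant, provided that
\begin{equation}\label{eqlehto}
\int_1^\infty\Big(\int_{S_r}K_f^{\,n-1}\Big)^{-\frac1{n-1}}dr=\infty .
\end{equation}
In particular, every entire quasiregular $\omega$-curve which omits $\Delta$ is constant.
\item A quasiregular $\omega$-curve $f\colon B_1\setminus\{0\}\to\CP^m\setminus\Delta$ extends to a quasiregular $\omega$-curve $B_1\to\CP^m$.
\end{enumerate}
\end{theorem}

Notice that the omitted set depends neither on $n$, nor on $\omega$, nor on the distortion. Condition \eqref{eqlehto} is sharp, see Remark \ref{remlehto}.

Next we consider curves in $\R^m$ and constant coefficient forms, the setting of \cite{OP,HT}. Here the analogue of an omitted point is an affine subspace of codimension $n$.

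\begin{theorem}\label{thmflat}
Let $2\leq n\leq m$ and $K\geq1$. There is a finite union $Z\subset\R^m$ of affine subspaces of codimension $n$ such that, for every constant coefficient $n$-volume form $\omega$, every $K$-quasiregular $\omega$-curve $f\colon\R^n\to\R^m\setminus Z$ is constant.
\end{theorem}

The set $Z$ has to depend on $K$ already for $n=2$, see Remark \ref{remcone}. Unlike Rickman's theorem, Theorem \ref{thmflat} concerns a suitably dense family of subspaces and not every large family. Its proof is by compactness and gives no explicit bound for their number.

The method behind Theorem \ref{thmpicard} yields much more than a statement on omitted sets. It extends Ahlfors' second main theorem from $\CP^1$ to $\CP^m$, with no assumption on the distortion.

\begin{theorem}\label{thmahlfors}
Let $\Sigma$ be a compact connected oriented surface, possibly with boundary. Let $f\in W^{1,2}(\Sigma,\CP^m)$ be continuous, and suppose that $f|_{\partial\Sigma}$ is in $W^{1,2}$ and omits $\Delta$. Then
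\begin{equation}\label{eqahlfors}
\Big|\int_\Sigma f^*\FS\Big|\leq \max\big\{0,\ \#f^{-1}(\Delta)-\chi(\Sigma)\big\}+C(m)\,L,
\end{equation}
where $L$ is the length of $f|_{\partial\Sigma}$ and points are counted without multiplicity.
\end{theorem}

For every $m$ there is a rational curve for which equality holds, see Remark \ref{remclosed}. A consequence is the following defect relation.

\begin{corollary}\label{cordefect}
If $f\colon\C\to\CP^m$ is a non-constant finite distortion $\FS$-curve which satisfies \eqref{eqlehto}, then
\[
\limsup_{r\to\infty}\frac{\#(f^{-1}(\Delta)\cap B_r)}{\int_{B_r}f^*\FS}\geq1 .
\]
\end{corollary}

Theorem \ref{thmahlfors} is of interest for holomorphic maps as well. Nevanlinna asked whether his second main theorem remains true when the target values are replaced by slowly growing meromorphic functions. After the work of Osgood \cite{Osgood} and Steinmetz \cite{Steinmetz}, in which multiplicities are counted, the problem was solved by Yamanoi \cite{Yamanoi}. His inequality has the coefficient $q-2-\varepsilon$ on the left and a constant depending on $q$ and $\varepsilon$ in front of the characteristics of the targets. We can remove $\varepsilon$. Below $T$ is the Nevanlinna characteristic, and $\overline N(r,a,g)$ is the integrated counting function of the points where $g=a$, without multiplicity.

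\begin{theorem}\label{thmmoving}
Let $q\geq3$, let $g,a_1,\dots,a_q$ be distinct meromorphic functions in $\C$ with $g$ non-constant, and put $T(r)=T(r,g)+\sum_iT(r,a_i)$. Then
\begin{multline*}
(q-2)T(r,g)\leq\sum_{i=1}^q\overline N(r,a_i,g)+(2q-3)\sum_{i=1}^qT(r,a_i)\\
+O\big(\sqrt{T(r)}\log T(r)\big)
\end{multline*}
as $r\to\infty$ outside a set $E$ with $\int_E d\log\log r<\infty$.
\end{theorem}

The idea of the proof of Theorems \ref{thmpicard} and \ref{thmahlfors} is that a point of $\CP^m\setminus\Delta$ is a configuration of $m+2$ points in the plane, up to similarity. The braid group acts on the real line, and the braids which can be performed in a small part of $\CP^m$ have a common fixed point. From this we construct a primitive of $\FS$ on the universal cover of $\CP^m\setminus\Delta$ which is bounded in the incomplete Fubini--Study metric.

Several of the ingredients come from elsewhere. Bounded primitives on the universal cover are the basis of Gromov's K\"ahler hyperbolicity \cite{Gromov}. The action of the braid group is due to Nielsen and Thurston \cite{SW}, and its translation number is Malyutin's twist number \cite{Malyutin}. For closed surfaces, actions on the circle were used to prove Szpiro-type inequalities in \cite{ABKP,BKP}, and bounds of Milnor--Wood type for sections of surface bundles are discussed in \cite{BKM}. The case $\partial\Sigma=\emptyset$ of Theorem \ref{thmahlfors} belongs to this circle of ideas. The new point is the estimate of the boundary term by Fubini--Study length, uniformly up to $\Delta$. Configuration spaces are also central in \cite{Yamanoi}, and the curve in our proof of Theorem \ref{thmmoving} is obtained from Kapranov's map \cite{Kapranov}. The proof of Theorem \ref{thmflat} uses a weighted form of the rescaling of Zalcman and Miniowitz \cite{Zalcman,Miniowitz}, and its use of $\log|f|$ is in the spirit of \cite{EL}.

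Section \ref{prelim} contains the facts we need about curves and about actions on the line. In section \ref{primitive} we construct the bounded primitive and prove Theorem \ref{thmahlfors}. Theorems \ref{thmpicard} and \ref{thmmoving} and Corollary \ref{cordefect} are proved in section \ref{proofs}, and Theorem \ref{thmflat} in section \ref{flat}. The examples are given in section \ref{counterexamples}.

\section{Preliminaries on quasiregular curves and translation numbers}\label{prelim}

If $f$ is a continuous $W^{1,n}_{loc}$ map of an open subset of $\R^n$ into a manifold and $\beta$ is a smooth $(n-1)$-form, then smooth approximation shows that $d(f^*\beta)=f^*d\beta$ weakly. Hence Stokes' formula holds on almost every ball and annulus with a given centre.

For $R\geq2$ we denote by $\eta_R$ the function which equals $1$ on $B_R$, equals $\log(R^2/|x|)/\log R$ on $B_{R^2}\setminus B_R$ and vanishes elsewhere. It satisfies
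\begin{equation}\label{eqcutoff}
\|\nabla\eta_R\|_n=C(n)(\log R)^{-\frac{n-1}n}.
\end{equation}

The next lemma is due to Onninen and Pankka \cite{OP}, see also \cite[Section 3]{HT}.

\begin{lemma}\label{lemmaOP}
Let $\omega$ be a constant coefficient $n$-volume form in $\R^m$ and let $f\colon\Omega\to\R^m$ be a $K$-quasiregular $\omega$-curve. There are $p>n$ and $C$, depending only on $n,m,K$, such that
\[
\|\eta\,|Df|\|_n\leq C\||f|\nabla\eta\|_n\quad\text{and}\quad
\Big(\fint_B|Df|^p\Big)^{1/p}\leq C\Big(\fint_{2B}|Df|^n\Big)^{1/n}
\]
for all Lipschitz $\eta\geq0$ with compact support in $\Omega$ and all balls with $2B\subset\subset\Omega$.
\end{lemma}

We use the following standard consequences. Such a curve is differentiable almost everywhere and maps null sets to sets of zero $\mathcal H^n$-measure. By \eqref{eqcutoff}, it is constant if it is entire and bounded. A locally bounded sequence of $K$-quasiregular $\omega_j$-curves is locally equicontinuous and bounded in $W^{1,p}_{loc}$. If $\omega_j\to\omega\neq0$, then its limits are $K$-quasiregular $\omega$-curves, by the weak continuity of minors.

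We also need a special case of the removability theorem of Ikonen \cite[Section 1.2]{Ikonen}.

\begin{lemma}\label{lemmaremov}
Let $\omega$ be an $n$-volume form on a closed manifold $N$. A quasiregular $\omega$-curve $f\colon B_1\setminus\{0\}\to N$ for which $|Df|^n$ is integrable near $0$ extends to a quasiregular $\omega$-curve in $B_1$.
\end{lemma}

Let $\mathcal T$ be the group of increasing homeomorphisms of $\R$ which commute with $t\mapsto t+1$. The \emph{translation number} $\tau(h)=\lim_{k\to\infty}h^k(t)/k$ of $h\in\mathcal T$ does not depend on $t$. It is invariant under conjugation, changes sign under inversion, vanishes if $h$ has a fixed point, and satisfies
\begin{equation}\label{eqdefect}
|\tau(h_1h_2)-\tau(h_1)-\tau(h_2)|\leq1,
\end{equation}
see \cite[Chapter 2]{Calegari}. The following is the Milnor--Wood inequality \cite{Milnor,Wood}.

\begin{lemma}\label{lemmaMW}
Let $\Sigma$ be a compact connected oriented surface with oriented boundary curves $c_1,\dots,c_b$, $b\geq1$, and let $\rho\colon\pi_1(\Sigma)\to\mathcal T$ be a homomorphism. Then $|\sum_j\tau(\rho(c_j))|\leq\max\{0,-\chi(\Sigma)\}$.
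\end{lemma}

\begin{proof}
This is clear for a disc. Otherwise let $k$ be the genus. The product of $k$ commutators and of conjugates of the $c_j$ is trivial. By \eqref{eqdefect}, the translation numbers of these $k+b$ factors have a sum of modulus at most $k+b-2$, and each commutator contributes at most $1$. This gives the bound $2k+b-2$.
\end{proof}

Let $S$ be the unit sphere of $\C^{m+1}$ and $\Pi\colon S\to\CP^m$ the Hopf map. Put
\[
X=\CP^m\setminus\Delta,\qquad Y=\Pi^{-1}(X),\qquad G=\pi_1(Y).
\]
To $z\in S$ we attach the points $0,z_0,\dots,z_m$ of $\C$, which we call the \emph{points of $z$}. They are never all equal, and they are distinct exactly when $z\in Y$. An open spherical cap $V\subset S$, smaller than a hemisphere, is called \emph{separated} if there is one straight line in $\C$ which, for every $z\in V$, contains none of the points of $z$ and has some of them on each side. Every point of $S$ lies in a separated cap. Let $\zeta\in G$ be the class of the fibre $s\mapsto e^{2\pi is}z$, $0\leq s\leq1$.

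The next lemma describes the Nielsen--Thurston action, see \cite{SW,Malyutin}. We recall the construction in order to verify the two properties that we use.

\begin{lemma}\label{lemmaNT}
There is a homomorphism $\rho\colon G\to\mathcal T$ such that
\begin{enumerate}
\item $\rho(\zeta)(t)=t+1$ for all $t$;
\item if $V$ is a separated cap, then the image of $\pi_1(V\cap Y)$ in $G$, which is defined up to conjugacy, has a common fixed point in $\R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q\subset\C$ be the set of points of the base point of $Y$. A loop in $Y$ is a motion of $Q$, and it extends to a compactly supported smooth isotopy of $\C$. The end map of this isotopy is determined by the class of the loop, up to a compactly supported isotopy fixing $Q$. With the appropriate order of composition this defines a homomorphism. The class $\zeta$ gives a Dehn twist about a large circle.

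Since $\#Q\geq3$, we can write $\C\setminus Q=\mathbb H/\Gamma$ for a Fuchsian group $\Gamma$ of finite covolume. We arrange that the cusp at infinity corresponds to $\infty\in\partial\mathbb H$, with stabilizer generated by $w\mapsto w+1$. A compactly supported diffeomorphism $\varphi$ fixing $Q$ has a unique lift $\tilde\varphi$ which is the identity for large $\operatorname{Im}w$. This lift is quasiconformal and commutes with $w\mapsto w+1$, so its boundary values belong to $\mathcal T$. They are determined by the automorphism of $\Gamma$ induced by $\tilde\varphi$, and hence by the isotopy class of $\varphi$. This defines $\rho$.

We may take the Dehn twist to be supported in a small neighbourhood of the cusp. Outside the horoballs over this neighbourhood its lift is $w\mapsto w\pm1$. After conjugating $\rho$ by $t\mapsto-t$ if necessary, we obtain (1).

A change of base point conjugates the end maps by a compactly supported diffeomorphism. Therefore in (2) there is a properly embedded line $\ell\subset\C\setminus Q$, with points of $Q$ on both sides, such that every element of the subgroup is represented by a map $\varphi$ which fixes $\ell$ pointwise. Take a lift $\tilde\ell$ which starts at $\infty\in\partial\mathbb H$. Each $\tilde\varphi$ fixes the initial part of $\tilde\ell$, and hence all of it. The other end of $\tilde\ell$ converges to a parabolic point $t$. If $t=\infty$, then closing up $\ell$ near infinity would give a loop homotopic to a multiple of a large circle. This is impossible, because the winding numbers of this loop about points on the two sides of $\ell$ differ by one. Thus $t\in\R$ is a common fixed point.
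\end{proof}

For a loop $\gamma$ in $Y$ we write $\tau(\gamma)$ for the translation number of its image under $\rho$.

\section{A bounded primitive and the second main theorem}\label{primitive}

Consider on $S$ the form $\alpha=\frac1{2\pi}\sum_j(x_j\,dy_j-y_j\,dx_j)$, where $z_j=x_j+iy_j$. It satisfies $d\alpha=\Pi^*\FS$, and it takes the value $1$ on the generator of the flow $z\mapsto e^{2\pi is}z$. The following lemma is the main step of the paper.

\begin{lemma}\label{lemmamain}
There is a constant $C=C(m)$ with the following properties.
\begin{enumerate}
\item On the universal cover of $X$, the pullback of $\FS$ has a smooth primitive whose norm in the pullback of the Fubini--Study metric is at most $C$.
\item Every absolutely continuous loop $\gamma$ in $Y$ satisfies
\[
\Big|\int_\gamma\alpha-\tau(\gamma)\Big|\leq C\,\operatorname{length}(\Pi\circ\gamma).
\]
\end{enumerate}
\end{lemma}

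\begin{proof}
Let $p\colon\tilde Y\to Y$ be the universal cover, with the pullback of the spherical metric, and let $G$ act on it by deck transformations. The flow $z\mapsto e^{2\pi is}z$ lifts to a flow of isometries $R_s$ of $\tilde Y$ with $R_1=\zeta$.

Cover the compact sphere $S$ by finitely many separated caps $V_a$, and let $\{\chi_a\}$ be a smooth partition of unity on $S$ subordinate to this cover. The set $S\setminus Y$ is a finite union of great spheres of codimension two, and caps are convex. Hence the sets $V_a\cap Y$ and $V_a\cap V_b\cap Y$ are connected or empty.

We call the components of $p^{-1}(V_a)$ the \emph{sheets} over $V_a$. The group $G$ permutes them transitively, and the stabilizer of a sheet is an image of $\pi_1(V_a\cap Y)$. For each $a$ choose one sheet $W_a$. By Lemma \ref{lemmaNT}(2) its stabilizer fixes a point $t_a\in\R$. Therefore
\[
t(gW_a)=\rho(g)(t_a),\qquad g\in G,
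\]
assigns a well defined number to every sheet, and $t(gW)=\rho(g)(t(W))$.

We claim that there is an integer $M$ such that
\begin{equation}\label{eqsheets}
|t(W)-t(W')|\leq M\qquad\text{whenever } W\cap W'\neq\emptyset .
\end{equation}
If $W$ and $W'$ lie over $V_a$ and $V_b$ and meet, then $W\cap W'$ contains a component of $p^{-1}(V_a\cap V_b)$, and this component determines the pair. Since $V_a\cap V_b\cap Y$ is connected, $G$ permutes these components transitively. So there are only finitely many $G$-orbits of intersecting pairs. Choose $M$ so that \eqref{eqsheets} holds for one pair in each orbit. As $M$ is an integer, the relation $|t-t'|\leq M$ is preserved by $\mathcal T$, and the claim follows.

For $x\in p^{-1}(V_a)$ let $W_a(x)$ be the sheet over $V_a$ which contains $x$, and define
\[
\Theta_0(x)=\sum_a\chi_a(p(x))\,t(W_a(x)),\qquad \Theta(x)=\int_0^1\Theta_0(R_sx)\,ds .
\]
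By \eqref{eqsheets} and the identity $\sum_a\chi_a=1$, on every sheet $W$ we have
\[
|\Theta_0-t(W)|\leq M\qquad\text{and}\qquad |d\Theta_0|\leq M\sum_a\sup|d\chi_a|.
\]
The maps $R_s$ are isometries and their orbits have speed $2\pi$. It follows that
\begin{equation}\label{eqTheta}
|d\Theta|\leq C\ \text{ on }\tilde Y,\qquad |\Theta-t(W)|\leq C\ \text{ on every sheet } W.
\end{equation}
Lemma \ref{lemmaNT}(1) gives $\Theta_0\circ R_1=\Theta_0+1$, and therefore $\Theta\circ R_s=\Theta+s$.

Now put $\beta=p^*\alpha-d\Theta$. This form is bounded, vanishes on the generator of the flow and satisfies $d\beta=(\Pi\circ p)^*\FS$. On the orthogonal complement of the generator, $d\Pi$ is a constant multiple of an isometry. Hence
\begin{equation}\label{eqbeta}
|\beta(\xi)|\leq C\,|d(\Pi\circ p)\xi|\qquad\text{for all }\xi\in T\tilde Y .
\end{equation}
The condition $z_0>0$ defines a smooth section $X\to Y$. It lifts to a map of the universal covers, and the pullback of $\beta$ under this map proves (1).

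For (2), let a lift of $\gamma$ run from $x$ to $gx$, and let $W$ be a sheet containing $x$. We integrate $\beta$ along the lift of the $k$-fold iterate of $\gamma$. By \eqref{eqbeta},
\[
\Big|k\int_\gamma\alpha-\Theta(g^kx)+\Theta(x)\Big|\leq Ck\operatorname{length}(\Pi\circ\gamma).
\]
By \eqref{eqTheta} we have $|\Theta(g^kx)-\rho(g)^k(t(W))|\leq C$. We divide by $k$ and let $k\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmahlfors}]
We may assume that $E=f^{-1}(\Delta)$ is finite. Suppose first that $\partial\Sigma\neq\emptyset$. Then principal circle bundles over $\Sigma$ are trivial, so $f$ has a continuous lift to $S$. We approximate this lift uniformly by a smooth map into $\C^{m+1}$, project onto the line $f(x)$ and normalize. This gives a lift $F\colon\Sigma\to S$ with the same regularity as $f$. If $c_1,\dots,c_b$ are the boundary curves, then
\[
\int_\Sigma f^*\FS=\int_\Sigma F^*d\alpha=\sum_j\int_{F\circ c_j}\alpha .
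\]
By Lemma \ref{lemmamain}(2), this differs from $\sum_j\tau(F\circ c_j)$ by at most $CL$.

Around the points of $E$ choose disjoint closed discs, each of which is mapped by $F$ into a separated cap. Let $\Sigma_0$ be the complement of their interiors. Then $F(\Sigma_0)\subset Y$ and $\chi(\Sigma_0)=\chi(\Sigma)-\#E$. By Lemma \ref{lemmaNT}(2), the images of the new boundary curves have translation number zero. Lemma \ref{lemmaMW}, applied to $\rho\circ F_*$, now gives
\[
\Big|\sum_j\tau(F\circ c_j)\Big|\leq\max\{0,\#E-\chi(\Sigma)\},
\]
and \eqref{eqahlfors} follows.

Let now $\Sigma$ be closed. If $E=\emptyset$, then the integral vanishes, because $\FS$ is exact on $X$. Otherwise we remove a small disc around one point of $E$, which does not change $\#E-\chi(\Sigma)$. Since $f\in W^{1,2}$, we can shrink the disc through circles on which $f$ is in $W^{1,2}$ and has length tending to zero. The first case then gives \eqref{eqahlfors} in the limit.
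\end{proof}

\section{Proofs of Theorems \ref{thmpicard} and \ref{thmmoving}}\label{proofs}

We begin with the length--area argument.

\begin{lemma}\label{lemmaLA}
Let $f\colon\R^n\setminus\overline{B_R}\to\CP^m$ be a finite distortion $\omega$-curve for which the integral in \eqref{eqlehto} diverges at infinity. Let $A>0$ be a locally absolutely continuous function, defined for large $r$, with $A'(r)=\int_{S_r}\star f^*\omega$. Then there is no constant $C$ such that $A(r)\leq C\int_{S_r}|Df|^{n-1}$ for almost all large $r$.
\end{lemma}

\begin{proof}
Suppose that there is one. Since $\|\omega\|$ is bounded below, \eqref{eqdist} and H\"older's inequality give
\[
A(r)\leq C\Big(\int_{S_r}K_f^{\,n-1}\Big)^{1/n}A'(r)^{\frac{n-1}n}.
\]
Hence the integrand in \eqref{eqlehto} is at most $CA'A^{-n/(n-1)}$. The integral of this function over $(r_0,\infty)$ is at most $CA(r_0)^{-1/(n-1)}$, which is a contradiction.
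\end{proof}

\begin{proof}[Proof of Theorem \ref{thmpicard}]
The cohomology of $\CP^m$ is generated by $\FS$. So $\omega=c\,\FS^{n/2}+d\sigma$ for a smooth form $\sigma$ on $\CP^m$, where the first term is absent when $n$ is odd. Let $\beta$ be the primitive from Lemma \ref{lemmamain}(1). Then $c\,\beta\wedge\FS^{n/2-1}+\sigma$ is a bounded primitive of $\omega$ on the universal cover of $X$.

In (1) we lift $f$ to this cover. Stokes' formula gives
\[
A(r):=\int_{B_r}f^*\omega\leq C\int_{S_r}|Df|^{n-1}
\]
for almost every $r$. By Lemma \ref{lemmaLA} the non-decreasing function $A$ vanishes identically. Thus $Df=0$ almost everywhere.

In (2) we precompose $f$ with a sense-preserving M\"obius map, so that it is defined for $|x|>1$. For almost all $r>r_0>1$ we have
\[
A(r):=\int_{B_r\setminus B_{r_0}}f^*\omega\leq C\int_{S_{r_0}}|Df|^{n-1}+C\int_{S_r}|Df|^{n-1}.
\]
For $n\geq3$ this follows as before, because the domain is simply connected. For $n=2$ it follows from Theorem \ref{thmahlfors} for an annulus and from Stokes' formula for $\sigma$. Fix $r_0$. If $A$ were unbounded, then for large $r$ the first term on the right could be absorbed, contrary to Lemma \ref{lemmaLA}. So $A$ is bounded. By \eqref{eqdist} and conformal invariance, the original curve has finite energy near the puncture, and Lemma \ref{lemmaremov} applies.
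\end{proof}

\begin{proof}[Proof of Corollary \ref{cordefect}]
Let $A(r)=\int_{B_r}f^*\FS$. Suppose that for some $\varepsilon\in(0,1)$ the disc $B_r$ contains at most $(1-\varepsilon)A(r)$ points of $f^{-1}(\Delta)$ for all large $r$. Then $f^{-1}(\Delta)$ is countable, and Theorem \ref{thmahlfors} gives $\varepsilon A(r)\leq C\int_{S_r}|Df|$ for almost all large $r$. This contradicts Lemma \ref{lemmaLA}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmmoving}]
For a holomorphic curve $f=[F_0]$, where $F_0$ is an entire vector function without zeros, we put $A(t)=\int_{B_t}f^*\FS$ and use the characteristic
\[
T(r,f)=\int_1^r\frac{A(t)}t\,dt=\fint_{S_r}\log|F_0|+O(1).
\]
For meromorphic functions it agrees with Nevanlinna's up to $O(1)$.

Represent $g$ and $a_i$ by entire maps $U,V_i\colon\C\to\C^2\setminus\{0\}$. The chordal distance is $[g,a_i]=|U\wedge V_i|/(|U||V_i|)\leq1$. For $i\neq j$ put
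\[
F_{ij}=(V_i\wedge V_j)\prod_{k\neq i,j}(U\wedge V_k),\qquad W=\prod_{j<k}V_j\wedge V_k .
\]
None of these entire functions vanishes identically. The Pl\"ucker relation for $U,V_i,V_j,V_q$ gives $F_{ij}=F_{iq}-F_{jq}$ for $i,j<q$. Let $F=(F_{1q},\dots,F_{q-1,q})$, and write $F=hF_0$, where $h$ is entire and $F_0$ has no zeros. We consider the curve $f=[F_0]\colon\C\to\CP^{q-2}$.

If $f(z)\in\Delta$, then some $F_{ij}$ vanishes at $z$. So either $g(z)=a_k(z)$ for some $k$, or $W(z)=0$. By Jensen's formula for $W$,
\begin{equation}\label{eqcount}
\int_1^r\#(f^{-1}(\Delta)\cap B_t)\frac{dt}t\leq\sum_i\overline N(r,a_i,g)+(q-1)\sum_iT(r,a_i)+O(1).
\end{equation}

Next we estimate $T(r,f)$. At a given point choose $i$ so that $[g,a_i]$ is smallest. Then $[g,a_k]\geq\frac12[a_i,a_k]$ for all $k$. For any $j\neq i$ we obtain
\[
\frac{|F_{ij}|}{|U|^{q-2}\prod_k|V_k|}=[a_i,a_j]\prod_{k\neq i,j}[g,a_k]\geq2^{2-q}\prod_{k\neq i}[a_i,a_k]\geq\frac{2^{2-q}|W|}{\prod_k|V_k|^{q-1}}.
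\]
Since $|F_{ij}|\leq2|F|$, this gives
\begin{equation}\label{eqheight}
|U|^{q-2}\,|W/h|\leq2^{q-1}|F_0|\prod_k|V_k|^{q-2}.
\end{equation}
In particular $W/h$ is entire, so the means of $\log|W/h|$ over $S_r$, $r\geq1$, are bounded below. Taking logarithmic means in \eqref{eqheight} we find
\begin{equation}\label{eqlower}
(q-2)T(r,g)\leq T(r,f)+(q-2)\sum_iT(r,a_i)+O(1).
\end{equation}
In the same way, the bound $|hF_0|\leq q|U|^{q-2}\prod_k|V_k|$ shows that $T(r,f)=O(T(r))$.

Let $L(t)$ be the length of $f|_{S_t}$. We apply Theorem \ref{thmahlfors} to the discs $\overline{B_t}$ and integrate with respect to $dt/t$. Since $L(t)^2\leq CtA'(t)$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eqint}
T(r,f)\leq\int_1^r\#(f^{-1}(\Delta)\cap B_t)\frac{dt}t+C\sqrt{A(r)\log r}.
\end{equation}
Put $y(r)=2+T(r,f)$, and let $E$ be the set of $r>e$ where $A(r)\log r>y\log^2y$. As $A(r)=ry'(r)$, we have
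\[
\int_E\frac{dr}{r\log r}\leq\int_2^\infty\frac{dy}{y\log^2y}<\infty .
\]
Outside $E$ the last term of \eqref{eqint} is $O(\sqrt{T(r)}\log T(r))$. The theorem follows from \eqref{eqlower}, \eqref{eqint} and \eqref{eqcount}.
\end{proof}

\begin{remark}\label{remclosed}
Take $g(z)=z$ and constant targets $a_i$. The curve $f$ above is then a rational curve of degree $m=q-2$, and it meets $\Delta$ only at the $q$ points $a_i$. So equality holds in \eqref{eqahlfors} with $\Sigma=\CP^1$.
\end{remark}

\section{Picard's theorem for constant coefficient forms}\label{flat}

The difficulty in Theorem \ref{thmflat} is that the target is not compact, so that rescaled curves may escape to infinity. We rescale with a weight which favours points where $|f|$ is small. An escaping limit is then a cone over the origin which approaches the origin at most at a polynomial rate, and we show that it would link an omitted subspace.

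\begin{proof}[Proof of Theorem \ref{thmflat}]
Choose surjective linear maps $P_i\colon\R^m\to\R^n$ and points $b_i\in\R^n$ so that the pairs $(P_i,b_i)$ are dense in $\R^{n\times m}\times\R^n$. Put
\[
Z_j=\bigcup_{i\leq j}\big(P_i^{-1}(b_i)\cup\ker P_i\big).
\]
Suppose that for every $j$ there is a non-constant $K$-quasiregular $\omega_j$-curve $f_j\colon\R^n\to\R^m\setminus Z_j$. We may assume that $\|\omega_j\|=1$ and, passing to subsequences freely, that $\omega_j\to\omega$.

\smallskip
\textit{Rescaling.} Let $r_j(x)$ be the largest $r$ such that $|f_j-f_j(x)|\leq\frac12(1+|f_j(x)|)$ on $B(x,r)$. It is finite because $f_j$ is unbounded, and it is locally bounded away from zero because $f_j$ is continuous. Put $\phi_j=(1+|f_j|)r_j$. There is a point $x_j$ such that
\[
\phi_j(x)\geq\tfrac12\phi_j(x_j)\qquad\text{whenever }|x-x_j|\leq j\,r_j(x_j).
\]
Otherwise we could find a sequence of points along which $\phi_j$ is at least halved at each step, and whose steps have length at most $jr_j\leq j\phi_j$. Such a sequence converges while $r_j$ tends to zero along it, which is impossible.

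Let $M_j=1+|f_j(x_j)|$ and define
\[
g_j(x)=\frac{f_j(x_j+r_j(x_j)x)}{M_j},\qquad d_j=\frac1{M_j^{-1}+|g_j|}.
\]
Then $d_j(0)=1$ and $\max_{\overline{B_1}}|g_j-g_j(0)|=\frac12$. By the choice of $x_j$, for $|x|\leq j$ we have
\begin{equation}\label{eqosc}
|g_j(x')-g_j(x)|\leq\frac1{2d_j(x)}\qquad\text{whenever }|x'-x|\leq\frac{d_j(x)}2 .
\end{equation}
For such $x'$ it follows that $d_j(x)\leq\frac32d_j(x')$. Hence for $|x|\leq j$ and all $x'$,
\begin{equation}\label{eqd}
d_j(x)\leq\max\big\{\tfrac32d_j(x'),\,2|x-x'|\big\}.
\end{equation}

The maps $g_j$ are equicontinuous on compact sets as maps into the sphere $\R^m\cup\{\infty\}$. Indeed, let $0<\delta<1$ and $|x|\leq j-1$. If $d_j(x)\leq\delta$, then \eqref{eqd} gives $|g_j|\geq\frac1{2\delta}-1$ on $B(x,\delta)$. If $d_j(x)>\delta$, then \eqref{eqosc} gives $|g_j|\leq2/\delta$ on $B(x,\delta/2)$, and Lemma \ref{lemmaOP} applies. So we may assume that $g_j$ converges locally uniformly to a continuous map $g\colon\R^n\to\R^m\cup\{\infty\}$. The open set $\Omega=\{g\neq\infty\}$ contains $\overline{B_1}$, the map $g$ is a $K$-quasiregular $\omega$-curve in $\Omega$, and
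\begin{equation}\label{eqnonconst}
\max_{\overline{B_1}}|g-g(0)|=\tfrac12 .
\end{equation}
By \eqref{eqdist}, at almost every point of $\Omega$ the differential $Dg$ is zero or has rank $n$.

\smallskip
\textit{The limit is a cone.} Suppose first that $M_j\to M<\infty$. By \eqref{eqnonconst} there is a point $x$ of differentiability where $Dg(x)$ has rank $n$. Choose a linear map $P$ such that $PDg(x)$ is invertible, and put $b=MPg(x)$. Then $MPg-b$ has degree $\pm1$ on a small sphere around $x$. The same is true of $M_jP_ig_j-b_i$, if $(P_i,b_i)$ is close to $(P,b)$ and $j\geq i$ is large. This map has no zeros, which is a contradiction.

Hence $M_j\to\infty$. Therefore $|g(0)|=1$, and \eqref{eqd} gives
\begin{equation}\label{eqgrowth}
1/|g(x)|\leq2+2|x|,\qquad x\in\R^n .
\end{equation}
For $j\geq i$ the map $P_ig_j$ is continuous and has no zeros in all of $\R^n$. By approximation we obtain the following property.
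\begin{itemize}
\item[$(*)$] If $\partial B\subset\Omega$ for a ball $B$, and if $P\in\R^{n\times m}$ is such that $Pg\neq0$ on $\partial B$, then $Pg\colon\partial B\to\R^n\setminus\{0\}$ has degree zero.
\end{itemize}
Notice that $B$ itself need not be contained in $\Omega$.

Let $x$ be a point of differentiability where $Dg(x)$ has rank $n$. Then $g(x)$ lies in the image of $Dg(x)$. Otherwise we could choose $P$ with $Pg(x)=0$ and $PDg(x)$ invertible, contrary to $(*)$. On $\R^m\setminus\{0\}$ consider the $(n-1)$-form
\[
\theta_y=|y|^{-n}\omega(y,\cdot,\dots,\cdot),\qquad d\theta=n\big(|y|^{-n}\omega-d\log|y|\wedge\theta\big).
\]
The contraction of $d\theta$ with $y$ is zero. Hence $g^*d\theta=0$ almost everywhere. This means that $g^*\theta$ is weakly closed in $\Omega$ and that $d\log|g|\wedge g^*\theta=|g|^{-n}g^*\omega$.

\smallskip
\textit{A sphere with non-zero flux.} Put $v=\max\{0,1-\log|g|\}$. This is a continuous $W^{1,n}_{loc}$ function in $\R^n$ whose support lies in $\Omega$. By \eqref{eqnonconst} we have $0<v<2$ on $\overline{B_1}$. Let $H=|Dg|/|g|$ where $v>0$ and $H=0$ elsewhere. Then $H$ is not almost everywhere zero on $B_1$, and $|\nabla v|\leq H$. On $\{v>0\}$ we have
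\begin{equation}\label{eqH}
|g^*\theta|\leq CH^{n-1}\qquad\text{and}\qquad H^n\leq-K\star(dv\wedge g^*\theta).
\end{equation}
Since $g^*\theta$ is closed, every $\varphi\in W^{1,n}$ with compact support in $\Omega$ satisfies
\begin{equation}\label{eqclosed}
\int d\varphi\wedge g^*\theta=0 .
\end{equation}

Take $\varphi=\eta_R^n\Phi(v)$, where $\Phi(t)=t$ or $\Phi(t)=\min\{t,3\}$. By \eqref{eqH} and H\"older's inequality,
\begin{equation}\label{eqcacc}
\int\eta_R^n\,\Phi'(v)H^n\leq C\|\Phi(v)\nabla\eta_R\|_n\,\|\eta_RH\|_n^{n-1}.
\end{equation}
The first choice gives $\|\eta_RH\|_n\leq C\|v\nabla\eta_R\|_n$. In view of \eqref{eqcutoff} this has two consequences. The function $v$ is unbounded, since otherwise $H=0$. Moreover $\|\eta_RH\|_n\leq C(\log R)^{1/n}$, since $v\leq C\log R$ on $B_{R^2}$ by \eqref{eqgrowth}.

With the second choice of $\Phi$, the right-hand side of \eqref{eqcacc} is therefore bounded independently of $R$. Thus the gradient of $w=\min\{v,3\}$ is in $L^n(\R^n)$. Morrey's inequality on spheres gives
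\[
\int_1^\infty\big(\osc_{S_R}w\big)^n\frac{dR}R<\infty .
\]
Next apply \eqref{eqclosed} to the function which equals $(v-\max_{S_R}v)^+$ in $B_R$ and is zero outside. By \eqref{eqH} this function vanishes. So $\max_{S_R}v=\max_{\overline{B_R}}v$, and this tends to $\infty$. It follows that $v>2$ on some sphere of radius greater than one, and hence on a shell $\{R_1\leq|x|\leq R_2\}$ with $1<R_1<R_2$.

Let $\eta$ be a smooth function with $\eta(r)=1$ for $r\leq R_1$ and $\eta(r)=0$ for $r\geq R_2$. We apply \eqref{eqclosed} to $\varphi=\eta(|x|)\min\{v,2\}$ and obtain
\begin{equation}\label{eqflux}
2\int_{R_1}^{R_2}\eta'(R)\int_{S_R}g^*\theta\,dR=-\int_{B_{R_1}\cap\{0<v<2\}}dv\wedge g^*\theta\geq\frac1K\int_{B_1}H^n>0 .
\end{equation}

\smallskip
\textit{The flux vanishes.} Let $\theta_0=|y|^{-n}\det(y,\cdot,\dots,\cdot)$ be the angle form of $\R^n$. Let $P$ be a random $n\times m$ matrix with independent standard Gaussian entries, and let $\omega(P)$ be the value of $\omega$ on its rows. We claim that
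\begin{equation}\label{eqcrofton}
\mathbb E\big[\omega(P)\,P^*\theta_0\big]=c(n)\,\theta,\qquad c(n)>0 .
\end{equation}
At a point $y$ the integrand is bounded by $C|P|^{2n-1}|Py|^{1-n}$, which has expectation $C|y|^{1-n}$. The two sides have the same homogeneity and vanish when contracted with $y$. By rotation invariance it is enough to evaluate them at $y=e_1$ on $e_2,\dots,e_n$, for an arbitrary form $\omega=\sum_I\omega_Idy_I$. Let $P_I$ be the submatrix with columns in $I$ and let $J=(1,\dots,n)$. The left-hand side equals
\[
\sum_I\omega_I\,\mathbb E\big[\det P_I\,\det P_J\,|Pe_1|^{-n}\big].
\]
For $I\neq J$ the expectation is zero, as we see by changing the sign of a column in $I\setminus J$. The remaining term is $c(n)\omega_J$, and \eqref{eqcrofton} follows.

For almost every $R\in(R_1,R_2)$ the restriction of $g$ to $S_R$ is in $W^{1,n}$. The compact set $g(S_R)$ does not contain $0$ and has zero $\mathcal H^n$-measure. For fixed $\Lambda$, the probability that $|P|\leq\Lambda$ and that $\ker P$ meets a given ball of radius $s$ centred in this set is $O(s^n)$. Hence almost surely $Pg\neq0$ on $S_R$. In that case $\int_{S_R}(Pg)^*\theta_0$ is a multiple of the degree, which is zero by $(*)$. Fubini's theorem and \eqref{eqcrofton} now give $\int_{S_R}g^*\theta=0$. This contradicts \eqref{eqflux}.
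\end{proof}

\section{Counterexamples to Picard's theorem}\label{counterexamples}

\begin{proof}[Proof of Theorem \ref{thmgeneral}]
We first construct a graph over $\C$ which meets each of $q$ lines in an annulus. We then pass to the exponential cover, where these intersections can be removed.

Put $\ell_t(x)=2tx-t^2$ for $t\in\R$ and $x\in\C$. Let $t(r)$ be the continuous function of $r\geq0$ which equals $j$ for $|r-j|\leq\frac14$, $j=0,\dots,q$, equals $q+1$ for $r\geq q+\frac34$, and is affine on the remaining intervals. Write $r=|x|$ and define $\phi(x)=\ell_{t(r)}(x)$. For $j=1,\dots,q$ we have
\[
\phi-\ell_j=(t(r)-j)\,b_j,\qquad b_j(x)=2x-t(r)-j .
\]
If $b_j(x)=0$, then $x=r\leq q+\frac12$ and $|r-j|=|t(r)-r|\leq\frac14$. Thus $t(r)=j$ and $x=j$. So $j$ is the only zero of $b_j$, and $\phi=\ell_j$ exactly on the annulus $\{|r-j|\leq\frac14\}$.

Now let $x=e^z$ and regard these functions as functions of $z\in\C$. The set $U_j=\{z\colon|r-j|\leq\frac12\}$ is a vertical strip. On the two outer strips $\{\frac14\leq\pm(r-j)\leq\frac12\}$ choose a continuous argument $\vartheta_j$ of $\pm b_j$. It is Lipschitz on each of them. We extend it to $U_j$ by interpolating linearly on horizontal segments, so that $|\nabla\vartheta_j|\leq C(1+|\operatorname{Im}z|)$. On all of $U_j$ we then have $\phi-\ell_j=|\phi-\ell_j|e^{i\vartheta_j}$. Define
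\[
\psi(z)=\phi(e^z)+\delta\sum_{j=1}^q\frac{(\frac12-|r-j|)^+}{1+|\operatorname{Im}z|}\,e^{i\vartheta_j(z)} .
\]
On $U_j$ the function $\psi-\ell_j$ is a positive multiple of $e^{i\vartheta_j}$. For $k\neq j$ the function $|\phi-\ell_k|$ has a positive lower bound on $U_j$. Hence for small $\delta>0$ we have $\psi(z)\neq\ell_j(e^z)$ for all $z\in\C$ and $j=1,\dots,q$. Moreover, $\psi$ is bounded and Lipschitz on the strip $U=\{\frac14\leq r\leq q+\frac34\}$ and holomorphic outside it.

For $\varepsilon>0$ put
\begin{gather*}
f(z)=[1:e^z:\varepsilon\psi(z):0:\dots:0],\\
H_j=\Big\{z_2=\varepsilon(2jz_1-j^2z_0)+\sum_{k=3}^mj^kz_k\Big\},\qquad j=1,\dots,q.
\end{gather*}
The curve $f$ omits every $H_j$. These hyperplanes are in general position, since their coefficients form a Vandermonde matrix up to scaling and permuting the columns. Outside $U$ the curve is holomorphic. On $U$ the pair $(f,Df)$ is almost everywhere within $C\varepsilon$ of the corresponding pair for the holomorphic immersion $[1:e^z:0:\dots:0]$. The latter pairs form a compact set on which $|Df|^2=\star f^*\FS>0$. So $f$ is $K$-quasiregular when $\varepsilon$ is small.
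\end{proof}

\begin{remark}\label{remlehto}
Condition \eqref{eqlehto} cannot be weakened. Let $k\geq1$ be continuous, equal to $1$ on $[0,1]$, and such that $\int_1^\infty\frac{dr}{rk(r)}<\infty$. This says exactly that \eqref{eqlehto} fails for the distortion function $k(|x|)$. The map
\[
x\mapsto\frac x{|x|}\exp\int_1^{|x|}\frac{dr}{rk(r)}
\]
has distortion $k(|x|)$ and maps $\R^n$ onto a ball. We compose it with a smooth embedding of the closed ball into $\CP^m\setminus\Delta$ on which $\omega$ is positive. The result is a non-constant entire $\omega$-curve which omits $\Delta$ and has distortion at most $Ck(|x|)$.
\end{remark}

\begin{remark}\label{remcone}
The set $Z$ in Theorem \ref{thmflat} cannot be chosen independently of $K$. As in the examples of \cite{HT}, we use a coordinate which the form does not see. Let $\omega$ be the standard symplectic form of $\C^2$ and let $Z$ be a finite union of proper real affine subspaces. Choose a unitary basis $v,w$ such that $v$ is parallel to none of them. Then $\dist(sv,Z)\geq cs-C$ for some $c>0$ and all $s>0$. For large $T$ the curve $f(z)=zw+T(1+|z|)v$ therefore omits $Z$. It satisfies $\star f^*\omega=1$ and $|Df|^2=1+T^2$, so it is quasiregular.
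\end{remark}

\end{document}
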